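# The fundamental lemma for unitary groups, by counting ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-archimedean local field. The fundamental lemma for the Lie algebra of an unramified unitary group in $n$ variables over $F$ is an identity between numbers of self-dual lattices. Laumon and Ngô proved it when $F$ has characteristic $p>n$. We give a short, self-contained proof for every $F$.

The outline comes from the local arguments of Beuzart-Plessis and Xiao. Their main analytic input is Zhang's theorem that transfer commutes with the Fourier transform. We replace it by a symmetry $b\mapsto b^{-1}$ of two explicit sums over lattices.

## 0. Introduction

### 0.1. The Langlands–Shelstad fundamental lemma

Let $F$ be a non-archimedean local field with residue field $\mathbb F_q$. Let $G=\mathrm U(n)$ be the quasi-split unitary group attached to the unramified quadratic extension of $F$, and let $H=\mathrm U(n_1)\times \mathrm U(n_2)$, with $n_1+n_2=n$. Take an integral elliptic element $\gamma$ of the Lie algebra of $H$ that is regular semisimple for $G$. Let $r$ be the valuation of the resultant of its two characteristic polynomials.

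The identity predicted by Langlands and Shelstad [La-Sh] compares a signed sum $\mathrm O^\kappa_\gamma$ of orbital integrals for $G$ with a plain sum $\mathrm{SO}^H_\gamma$ of orbital integrals for $H$.

**FUNDAMENTAL LEMMA.** — $\mathrm O^\kappa_\gamma=(-1)^rq^r\,\mathrm{SO}^H_\gamma$.

The precise statement is Theorem 1.5.1. It is Théorème 1.5.1 of [La-Ng], with no hypothesis on the characteristic.

### 0.2. The strategy

Laumon and Ngô use the equivariant cohomology of the Hitchin fibration. The proofs for general groups, by Ngô [Ngo] and by Groechenig, Wyss and Ziegler [G-W-Z], also rest on that fibration.

The simplest earlier proof known to us combines three papers.

- Zhang [Zha, Theorem 4.17] shows that Jacquet–Rallis transfer commutes with partial Fourier transforms.
- Beuzart-Plessis [BP] uses this to make the Weil representation act on spaces of orbital integrals. He deduces the Jacquet–Rallis fundamental lemma [Ja-Ra] by an induction inspired by Jacquet's work (see [Jac]).
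- Xiao [Xia] passes to the endoscopic lemma through germ expansions, regularized nilpotent orbital integrals and parabolic descent.

These papers work in characteristic zero. To reach the fields of [La-Ng] one also needs a change of characteristic, such as [Wal] (see also [Ba-It]).

We keep the induction of Beuzart-Plessis and the descent of Xiao. The Jacquet–Rallis lemma, in the lattice form given by Yun [Yun 1], is an equality between two counts of ideals attached to a finite ring $\mathcal O[T]/(P,Q)$. For fixed $P$, we regard both counts as functions on the algebra $E=F[T]/(P)$ and take their ordinary Fourier transforms on $E$. The first transform is

$$b\longmapsto\sum_{L\ni 1,\,b}(-q)^{-[L:R]},$$

where $L$ runs over the fractional ideals of $R=\mathcal O[T]/(P)$. Its behaviour under $b\mapsto b^{-1}$ is seen by replacing $L$ with $b^{-1}L$. The second transform is an average of Gauss integrals, each of which behaves in the same way.

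This observation, Proposition 2.3.2, is the main simplification. It takes the place of Zhang's theorem, and no theory of transfer or Weil representation is then needed. A second simplification is that a product of two generating series replaces the germ expansions and the regularization.

### 0.3. Plan of the article

Chapter 1 states the theorem in terms of lattices. Chapter 2 proves the identity between counts of ideals. Chapter 3 deduces the theorem from it. The appendix computes a Gauss integral.

### 0.4. What is assumed

Besides linear algebra and Haar measure, we use the injectivity of the Fourier transform on $L^1(F^n)$ and the basic theory of local fields [Ser]. In particular, in an unramified extension the trace is surjective on integers and the norm is surjective on units. No result of the other references enters the proofs.

### 0.5. Credits

Lemma 2.4.1 is an elementary version of the last step of [BP]. Proposition 3.1.2 corresponds to Xiao's nilpotent identity for the unit functions. Lemma 3.2.1 is the usual count behind parabolic descent, as in [Ka-Lu, §5].

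Zeta functions of orders are related to orbital integrals by Yun [Yun 2] and, for unitary groups, by Cai and Cui [Ca-Cu]. Integration over the centralizer, as in Lemma 2.3.1, is standard. Mao and Wan [Ma-Wa] use it to reduce an orthogonal analogue of Zhang's theorem to a binary kernel identity.

## 1. Orbital integrals as numbers of lattices

### 1.1. The data

Let $F$ be any non-archimedean local field, with ring of integers $\mathcal O$, uniformizer $\varpi$, valuation $v$ and residue field $\mathbb F_q$. Let $F'$ be its unramified quadratic extension, with ring of integers $\mathcal O'$ and conjugation $x\mapsto\bar x$. For an $\mathcal O$-algebra $A$, put $A'=A\otimes_{\mathcal O}\mathcal O'$. Fix $\varepsilon\in\mathcal O'^\times$ with $\bar\varepsilon=-\varepsilon$.

Let $(E_i)_{i\in I}$ be a finite family of finite separable extensions of $F$ such that each $E_i'$ is a field. Thus $E_i/F$ has odd residue degree and $E_i'/E_i$ is unramified. For each $i$, let $\gamma_i$ be an integral generator of $E_i'$ over $F'$ with $\bar\gamma_i=-\gamma_i$. The minimal polynomials of the $\gamma_i$ over $F'$ are assumed pairwise coprime.

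The element $t_i=\gamma_i/\varepsilon$ is an integral generator of $E_i$ over $F$. Let $P_i\in\mathcal O[T]$ be its minimal polynomial. For non-empty $J\subset I$, put

$$P_J=\prod_{i\in J}P_i,\qquad R_J=\mathcal O[T]/(P_J),\qquad E_J=F[T]/(P_J)=\prod_{i\in J}E_i .$$

An $\mathcal O'$-lattice in $E_J'$ is stable under $\gamma_J=(\gamma_i)_{i\in J}$ if and only if it is an $R_J'$-module. Choose uniformizers $\pi_i$ of the $E_i$, and write $\pi^a=(\pi_i^{a_i})_{i\in J}$ for $a\in\mathbb Z^J$.

Finally, fix a partition $I=I_1\amalg I_2$ into non-empty sets, and put

$$r=v\bigl(\operatorname{Res}(P_{I_1},P_{I_2})\bigr)=\sum_{i\in I_1,\ j\in I_2}v\bigl(\operatorname{Res}(P_i,P_j)\bigr).$$

Since $\varepsilon$ is a unit, the minimal polynomials of the $\gamma_i$ give the same integer.

### 1.2. Lattices and their invariants

In this section and the next, $P\in\mathcal O[T]$ is an arbitrary monic separable polynomial of degree $n\ge1$. Put $R=\mathcal O[T]/(P)$ and $E=F[T]/(P)$, and let $t$ be the class of $T$.

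A *lattice in $E$* will mean an $R$-stable $\mathcal O$-lattice of full rank. A *lattice in $E'$* will mean an $R'$-stable $\mathcal O'$-lattice of full rank. Normalize the additive Haar measures by $\operatorname{vol}R=\operatorname{vol}R'=1$. The non-invertible elements of $E$ and of $E'$ have measure zero.

For lattices in $E$, define the integer $[L_1:L_2]$ by $\operatorname{vol}L_1=q^{[L_1:L_2]}\operatorname{vol}L_2$. For $x\in E^\times$, put

$$\nu(x)=v(\operatorname{Nr}_{E/F}x)=[L:xL],\qquad \|x\|=q^{-\nu(x)} .$$

Let $\ell(x)$ be the coefficient of $t^{n-1}$ when $x$ is written in the basis $1,t,\dots,t^{n-1}$. Comparing leading coefficients in Lagrange's interpolation formula gives Euler's formula

$$\ell(x)=\operatorname{Tr}_{E/F}\bigl(x/\dot P(t)\bigr),\qquad \dot P=dP/dT .$$

Since $\ell(t^{i+j})$ is $0$ for $i+j<n-1$ and $1$ for $i+j=n-1$, the lattice $R$ is self-dual for the pairing $\ell(xy)$. The dual of a lattice $L$ is therefore

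$$L^\vee=\{x\mid \ell(xL)\subset\mathcal O\}=\{x\mid xL\subset R\}.$$

We have $L^{\vee\vee}=L$ and $\operatorname{vol}L^\vee=q^{-[L:R]}$.

**LEMMA 1.2.1.** — *Let $K$ be $E$ or $E'$. Write $K$ as a product of fields, and let $X\subset K^\times$ be the group generated by one uniformizer from each factor. Then $X$ acts freely on the lattices in $K$, with finitely many orbits.*

*Proof.* Let $\mathcal O_K$ be the maximal order. Choose $m$ such that $\varpi^m\mathcal O_K$ lies in $R$, respectively $R'$. For each lattice $L$ there is a unique $x\in X$ with $\mathcal O_K\,xL=\mathcal O_K$. Then $\varpi^m\mathcal O_K\subset xL\subset\mathcal O_K$, which leaves finitely many possibilities for $xL$. □

### 1.3. Hermitian forms

Extend $\ell$ to $E'$ by $F'$-linearity. For $c\in E^\times$, consider the hermitian form

$$h_c(x,y)=\ell(c\bar xy)=\operatorname{Tr}_{E'/F'}\Bigl(\frac{c}{\dot P(t)}\,\bar xy\Bigr).$$

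These are the forms of [La-Ng], where the parameter is $c/\dot P(t)$ rather than $c$. The discriminant of $h_c$ has valuation $\nu(c)$ modulo $2$. The orthogonal of a lattice $M\subset E'$ is

$$M^{\perp_c}=\{x\mid h_c(x,M)\subset\mathcal O'\}=\{x\mid c\bar xM\subset R'\}.$$

Put

$$C(M)=\{c\in E^\times\mid M^{\perp_c}=M\}.$$

This set is stable under $R^\times$, so it is open. It is bounded, because $\varpi^m\in M$ implies $\varpi^{2m}C(M)\subset R$. For $x\in E'^\times$, multiplication by $x^{-1}$ is an isometry from $h_c$ to $h_{cx\bar x}$. Hence

$$C(x^{-1}M)=x\bar x\,C(M). \tag{1}$$

### 1.4. Self-dual lattices

Now take $P=P_J$, and let $N_J(c)$ be the number of lattices in $E_J'$ that are self-dual for $h_c$.

The group $X_J=\{\pi^a\mid a\in\mathbb Z^J\}$ can serve as $X$ in Lemma 1.2.1 for both $E_J$ and $E'_J$. Since $(\pi^aM)^{\perp_c}=\pi^{-a}M^{\perp_c}$, each orbit contains at most one self-dual lattice. So $N_J(c)$ is finite. By (1), it depends only on the parities of the $v_{E_i}(c_i)$.

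Let $\lambda_J(c)\in(\mathbb Z/2)^J$ record the parities of the valuations of the discriminants of $h_c$ on the summands $E_i'$. Put $\lambda_J^0=\lambda_J(1)$. Passing from $h_1$ to $h_c$ multiplies the $i$-th discriminant by $\operatorname{Nr}_{E_i/F}c_i$. As the residue degrees are odd,

$$\lambda_J(c)=\lambda_J^0+\bigl(v_{E_i}(c_i)\bigr)_{i\in J}. \tag{2}$$

We may thus define $\mathrm O^\lambda_{\gamma_J}=N_J(c)$, for any $c$ with $\lambda_J(c)=\lambda$. A form with a self-dual lattice has discriminant of even valuation. So this number vanishes unless $\lambda$ belongs to

$$\Lambda_J=\Bigl\{\lambda\in(\mathbb Z/2)^J\Bigm|\sum_i\lambda_i=0\Bigr\}.$$

Note that $\lambda^0_J\in\Lambda_J$.

### 1.5. Statement of the theorem

Put $\kappa(\lambda)=(-1)^{\sum_{i\in I_2}\lambda_i}$. As in [La-Ng, 1.5], the $\kappa$-orbital integral and the stable orbital integral are

$$\mathrm O^\kappa_\gamma=\sum_{\lambda\in\Lambda_I}\kappa\bigl(\lambda-(\lambda^0_{I_1},\lambda^0_{I_2})\bigr)\,\mathrm O^\lambda_{\gamma_I},\qquad 
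\mathrm{SO}^H_\gamma=\prod_{j=1,2}\ \sum_{\lambda\in\Lambda_{I_j}}\mathrm O^\lambda_{\gamma_{I_j}} .$$

**THEOREM 1.5.1.** — *For all data as in 1.1, we have* $\mathrm O^\kappa_\gamma=(-1)^rq^r\,\mathrm{SO}^H_\gamma$.

We first account for the sign. For $z\in\{\pm1\}^J$, put

$$S_J(z)=\sum_{a\in\{0,1\}^J}N_J(\pi^a)\,z^a .$$

Write $\mathbf 1=(1,\dots,1)$, and let $s\in\{\pm1\}^I$ equal $1$ on $I_1$ and $-1$ on $I_2$.

The form $h_1$ for $I$ restricts on $E'_{I_2}$ to the form $h_c$ for $I_2$ with $c=P_{I_1}(t)^{-1}$, and $\nu(c)=-r$. Hence $\kappa(\lambda_I^0)=(-1)^r$. On the other hand, $\kappa(\lambda^0_{I_1},\lambda^0_{I_2})=1$ because $\lambda^0_{I_2}\in\Lambda_{I_2}$. By (2), it follows that $\mathrm O^\kappa_\gamma=(-1)^rS_I(s)$. The theorem is therefore equivalent to

$$S_I(s)=q^r\,S_{I_1}(\mathbf 1)\,S_{I_2}(\mathbf 1). \tag{3}$$

## 2. An identity for finite rings

### 2.1. Two counts of ideals

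For a commutative $\mathcal O$-algebra $A$ of finite length, put

$$\alpha(A)=\sum_{\mathfrak a\text{ ideal of }A}(-1)^{\operatorname{length}_{\mathcal O}\mathfrak a},\qquad
\beta(A)=\#\{\mathfrak b\text{ ideal of }A'\mid \bar{\mathfrak b}=\operatorname{Ann}\mathfrak b\}.$$

**THEOREM 2.1.1.** — *Let $P,Q\in\mathcal O[T]$, with $P$ monic. If $A=\mathcal O[T]/(P,Q)$ has finite length, then $\alpha(A)=\beta(A)$.*

The proof occupies this chapter. In 2.2–2.4, $P$ is any monic separable polynomial of degree $n\geq1$, and the notation is that of 1.2 and 1.3.

### 2.2. Two functions on $E$

For $c\in E^\times$, put

$$f(c)=\sum_{L\ni1}(-1)^{[L:R]}\,1_{L^\vee}(c),\qquad g(c)=\sum_{M\ni1}1_{C(M)}(c),$$

where $L$ runs over lattices in $E$ and $M$ over lattices in $E'$.

**LEMMA 2.2.1.** — *These sums are finite, and they vanish for $c\notin R$. For $c\in R\cap E^\times$, we have $f(c)=\alpha(R/cR)$ and $g(c)=\beta(R/cR)$. In particular, $f$ and $g$ are invariant under $R^\times$, hence locally constant on $E^\times$.*

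*Proof.* A lattice $L$ contributes exactly when $R\subset L\subset c^{-1}R$. A contributing $M$ satisfies $R'\subset M=M^{\perp_c}\subset c^{-1}R'$. Either condition forces $c\in R$.

Suppose that $c\in R$, and let $A=R/cR$. The map $L\mapsto cL/cR$ is a bijection from the contributing lattices to the ideals of $A$. The ideal $cL/cR$ has length $[L:R]$. This gives the formula for $f$.

In the same way, the lattices between $R'$ and $c^{-1}R'$ correspond to the ideals $\mathfrak b=cM/cR'$ of $A'$. For such a lattice,

$$cM^{\perp_c}=\{y\in R'\mid \bar y\cdot cM\subset cR'\}.$$

So $M^{\perp_c}$ corresponds to the conjugate of $\operatorname{Ann}\mathfrak b$. This gives the formula for $g$. □

### 2.3. The inversion symmetry

Fix a character $\psi$ of $F$ that is trivial on $\mathcal O$ and non-trivial on $\varpi^{-1}\mathcal O$. For $\phi\in L^1(E)$, put

$$\hat\phi(b)=\int_E\phi(c)\,\psi(\ell(bc))\,dc .$$

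This is a bounded continuous function of $b\in E$.

**LEMMA 2.3.1.** — *Let $K$ be $E$ or $E'$. Let $\mathcal C_K$ be a set of representatives for the lattices in $K$ modulo $K^\times$, and let $U_L\subset K^\times$ be the stabilizer of $L$. Put $\mu(x)=\|x\|$ if $K=E$, and $\mu(x)=\|x\bar x\|$ if $K=E'$. Then $\mathcal C_K$ is finite, and*

$$\sum_{L\ni1}w(L)=\sum_{L\in\mathcal C_K}\frac1{\operatorname{vol}U_L}\int_{L\cap K^\times}w(x^{-1}L)\,\frac{dx}{\mu(x)}$$

*for every non-negative or summable function $w$ on the lattices containing $1$.*

*Proof.* Finiteness follows from Lemma 1.2.1. The group $U_L$ lies between the unit group of $R$, respectively $R'$, and that of the maximal order. So it is compact and open, and $\mu$ is trivial on it.

The lattice $x^{-1}L$ contains $1$ exactly when $x\in L$. The elements that give this same lattice form the coset $xU_L$, whose volume is $\mu(x)\operatorname{vol}U_L$. □

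**PROPOSITION 2.3.2.** — *The functions $f$ and $g$ are integrable on $E$. For $\phi=f$ and for $\phi=g$,*

$$\hat\phi(b^{-1})=(-q)^{-\nu(b)}\,\hat\phi(b)\qquad(b\in E^\times). \tag{4}$$

*Proof.* We begin with $f$. Since $(x^{-1}L)^\vee=xL^\vee$, Lemma 2.3.1 gives

$$\sum_{L\ni1}\operatorname{vol}L^\vee=\sum_{L\in\mathcal C_E}\frac{\operatorname{vol}L\cdot\operatorname{vol}L^\vee}{\operatorname{vol}U_L}<\infty .$$

So $f$ is integrable and may be transformed term by term. The transform of $1_{L^\vee}$ is $q^{-[L:R]}1_L$. Hence

$$\hat f(b)=\sum_{L\ni1,\,b}(-q)^{-[L:R]} .$$

The map $L\mapsto b^{-1}L$ is a bijection from the lattices containing $1$ and $b$ to those containing $b^{-1}$ and $1$. It adds $\nu(b)$ to $[L:R]$. This proves (4) for $f$.

For $g$, apply Lemma 2.3.1 to

$$w_b(M)=\int_{C(M)}\psi(\ell(bc))\,dc .$$

By (1),

$$w_b(x^{-1}M)=\|x\bar x\|\int_{C(M)}\psi\bigl(h_c(x,bx)\bigr)\,dc .$$

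The case $b=0$ gives

$$\int_Eg(c)\,dc=\sum_{M\ni1}w_0(M)=\sum_{M\in\mathcal C_{E'}}\frac{\operatorname{vol}M\cdot\operatorname{vol}C(M)}{\operatorname{vol}U_M}<\infty .$$

As $|w_b|\le w_0$, the lemma applies for every $b$, and

$$\hat g(b)=\sum_{M\ni1}w_b(M)=\sum_{M\in\mathcal C_{E'}}\frac1{\operatorname{vol}U_M}\int_{C(M)}\left(\int_M\psi\bigl(h_c(x,bx)\bigr)\,dx\right)dc .$$

In the inner integral, $M$ is self-dual for $h_c$. Multiplication by $b\in E^\times$ is self-adjoint, and its determinant over $F'$ has valuation $\nu(b)$. By Lemma A.1.1, replacing $b$ with $b^{-1}$ multiplies the inner integral by $(-q)^{-\nu(b)}$. This proves (4) for $g$. □

### 2.4. A vanishing lemma

**LEMMA 2.4.1.** — *Let $\phi\in L^1(E)$ satisfy (4) and vanish outside $\{c\mid\ell(c)\in\varpi\mathcal O\}$. Then $\phi=0$ almost everywhere.*

*Proof.* The support condition gives $\hat\phi(b+u)=\hat\phi(b)$ for every scalar $u\in\varpi^{-1}\mathcal O$. For $x,y\in E^\times$, put

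$$D(x,y)=\|x\|^{-1}\,|\hat\phi(y/x)| .$$

By (4), $D(x,y)=D(y,x)$. So $D$ is unchanged when we add to either variable $u$ times the other, for $u\in\varpi^{-1}\mathcal O$, as long as both remain invertible.

Suppose that $b$ and $b+\varpi^{-1}$ are invertible. Taking $u=\varpi^{-1},\,-\varpi,\,\varpi^{-1}$ in turn, we get

$$D(1,b)=D(1,\,b+\varpi^{-1})=D(-\varpi b,\,b+\varpi^{-1})=D(-\varpi b,\,\varpi^{-1}).$$

The last term equals $D(\varpi^{-1},-\varpi b)$, and $\|\varpi\|=q^{-n}$. Therefore

$$|\hat\phi(b)|=q^{-n}\,|\hat\phi(-\varpi^2b)| .$$

Such $b$ are dense in $E$, so $\sup|\hat\phi|\le q^{-n}\sup|\hat\phi|$. The supremum is finite, hence zero. □

### 2.5. Proof of Theorem 2.1.1

We use induction on $n=\deg P$. If $n=0$, then $A=0$ and both counts equal $1$. Let $n\ge1$.

We may assume that $P$ is separable. Indeed, choose $m$ with $\varpi^m\in(P,Q)$. The discriminant is a non-zero polynomial in the coefficients, so there is a monic separable $\tilde P$ of degree $n$ with $\tilde P\equiv P \pmod{\varpi^{m+1}}$. The finitely generated $\mathcal O$-module $B=\mathcal O[T]/(\tilde P,Q)$ satisfies $\varpi^mB=\varpi^{m+1}B$. By Nakayama's lemma, $\varpi^mB=0$. Both $(P,Q)$ and $(\tilde P,Q)$ thus contain $\varpi^m$, so they are equal.

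Now consider $\phi=f-g$. Let $c\in R\cap E^\times$ be such that $\ell(c)$ is a unit. Then $c=\ell(c)P^\flat(t)$, where $P^\flat\in\mathcal O[T]$ is monic of degree $n-1$, and

$$R/cR=\mathcal O[T]/(P^\flat,P).$$

The induction hypothesis applies to the pair $(P^\flat,P)$. With Lemma 2.2.1, it gives $\phi(c)=0$.

Since $\phi$ also vanishes outside $R$, it vanishes outside $\{c\mid\ell(c)\in\varpi\mathcal O\}$. By Proposition 2.3.2 and Lemma 2.4.1, $\phi=0$ almost everywhere. As $\phi$ is locally constant on $E^\times$, it vanishes on all of $E^\times$.

Finally, $Q(t)$ is invertible in $E$ because $A$ has finite length. Evaluating $\phi$ at $Q(t)$ gives $\alpha(A)=\beta(A)$. □

## 3. The passage from ideals to orbital integrals

### 3.1. Generating series

Return to the data of 1.1, and take $P=P_J$. We work with formal series in $z=(z_i)_{i\in J}$ whose exponents are bounded below. For a lattice $L\subset E_J$, put

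$$p_L(z)=\prod_{i\in J}(1-z_i)\sum_{a\in\mathbb Z^J}1_L(\pi^a)\,z^a .$$

**LEMMA 3.1.1.** — *The series $p_L$ is a Laurent polynomial, and $p_L(\mathbf 1)=1$. For non-empty $J_0\subset J$, setting $z_i=1$ for all $i\notin J_0$ turns $p_L$ into $p_{L\cap E_{J_0}}$.*

*Proof.* Let $\phi$ be a locally constant, compactly supported function on one field $E_i$. Then

$$(1-z_i)\sum_a\phi(\pi_i^a)z_i^a=\sum_a\bigl(\phi(\pi_i^a)-\phi(\pi_i^{a-1})\bigr)z_i^a .$$

The right side is a finite sum, and at $z_i=1$ it telescopes to $\phi(0)$. The lemma follows, since $1_L$ is a finite sum of products of such functions. □

**PROPOSITION 3.1.2.** — *Let $\mathcal L$ be any set of representatives for the lattices in $E_J$ modulo $X_J$. For $z\in\{\pm1\}^J$,*

$$S_J(z)=\sum_{L\in\mathcal L}(-1)^{[L:R_J]}\,p_L(-z)\,p_{L^\vee}(z). \tag{5}$$

*In particular,*

$$S_J(\mathbf 1)=\sum_{L\in\mathcal L}(-1)^{[L:R_J]}\,p_L(-\mathbf 1). \tag{6}$$

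*Proof.* The set $\mathcal L$ is finite, so the right side of (5) is a Laurent polynomial. Call it $p(z)=\sum_e p_ez^e$.

Every lattice is uniquely of the form $\pi^{-u}L$, with $L\in\mathcal L$ and $u\in\mathbb Z^J$. Its dual is $\pi^uL^\vee$. Since the residue degrees are odd, $[\pi^{-u}L:R_J]\equiv[L:R_J]+\sum u_i \pmod 2$. Thus

$$f(\pi^a)=\sum_{L\in\mathcal L}(-1)^{[L:R_J]}\sum_u(-1)^{\sum u_i}\,1_L(\pi^u)\,1_{L^\vee}(\pi^{a-u}).$$

The inner sum is a convolution. Chapter 2 shows that $f=g$, so

$$\sum_ag(\pi^a)z^a=\frac{p(z)}{\prod_i(1+z_i)(1-z_i)}=p(z)\sum_{u\in\mathbb Z_{\ge0}^J}z^{2u}.$$

Fix $a\in\{0,1\}^J$. When all the $u_i$ are large, the coefficient of $z^{a+2u}$ gives

$$g(\pi^{a+2u})=\sum_{e\equiv a\ (\mathrm{mod}\ 2)}p_e .$$

On the other hand, (1) shows that $g(\pi^{a+2u})$ counts the lattices that are self-dual for $h_{\pi^a}$ and contain $\pi^u$. There are finitely many self-dual lattices, and each contains $\pi^u$ when all the $u_i$ are large. Hence

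$$N_J(\pi^a)=\sum_{e\equiv a\ (\mathrm{mod}\ 2)}p_e .$$

Multiplying by $z^a$ and summing over $a$ gives (5). Formula (6) follows because $p_{L^\vee}(\mathbf 1)=1$. □

### 3.2. Gluing two lattices

Take $J=I$. Write $R=R_I$, and $V_j=E_{I_j}$, $R_j=R_{I_j}$ for $j=1,2$. Thus $E_I=V_1\oplus V_2$.

**LEMMA 3.2.1.** — *Let $L_1\subset V_1$ and $L_2\subset V_2$ be lattices. There are exactly $q^r$ lattices $L\subset E_I$ such that*

$$L\cap V_1=L_1,\qquad L^\vee\cap V_2=L_2 .$$

*Each of them satisfies $[L:R]=[L_1:R_1]-[L_2:R_2]$.*

*Proof.* The spaces $V_1$ and $V_2$ are orthogonal for the pairing $\ell(xy)$ of $E_I$. So $L^\vee\cap V_2$ is the dual of the projection $\operatorname{pr}_2L$, for the restriction of this pairing to $V_2$. Let $L_2^*$ be the dual of $L_2$ for the same restriction. The second condition then reads $\operatorname{pr}_2L=L_2^*$.

The $\mathcal O$-lattices with $L\cap V_1=L_1$ and $\operatorname{pr}_2L=L_2^*$ are the inverse images of the graphs of the maps

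$$\xi\in\operatorname{Hom}_{\mathcal O}(L_2^*,V_1/L_1)=W\otimes_{\mathcal O}F/\mathcal O,\qquad W=\operatorname{Hom}_{\mathcal O}(L_2^*,L_1).$$

Such an $\mathcal O$-lattice is $R$-stable if and only if $t\xi-\xi t=0$. The eigenvalues of the endomorphism $\xi\mapsto t\xi-\xi t$ of $W$ are the differences between a root of $P_{I_1}$ and a root of $P_{I_2}$. Its determinant therefore has valuation $r$. By the elementary divisor theorem, its kernel on $W\otimes F/\mathcal O$ has $q^r$ elements.

Since $R=R^\vee$, the dual of $\operatorname{pr}_2R$ is $R\cap V_2$. Hence

$$[L:R]=[L_1:R\cap V_1]+[L_2^*:\operatorname{pr}_2R]=[L_1:R\cap V_1]-[L_2:R\cap V_2].$$

Finally, $R\cap V_1=P_{I_2}(t)R_1$ has colength $r$ in $R_1$, and $R\cap V_2=P_{I_1}(t)R_2$ has colength $r$ in $R_2$. The two contributions cancel. □

### 3.3. End of the proof of the fundamental lemma

For $j=1,2$, choose representatives $\mathcal L_j$ for the lattices in $V_j$ modulo $X_{I_j}$. To a lattice $L\subset E_I$ attach the pair

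$$(L_1,L_2)=(L\cap V_1,\ L^\vee\cap V_2).$$

Multiplying $L$ by $(x_1,x_2)\in X_I$ changes this pair into $(x_1L_1,x_2^{-1}L_2)$. The actions are free. So the lattices whose pair lies in $\mathcal L_1\times\mathcal L_2$ form a set $\mathcal L$ of representatives modulo $X_I$.

Recall that $s$ equals $1$ on $I_1$ and $-1$ on $I_2$. Lemma 3.1.1 gives

$$p_L(-s)=p_{L_1}(-\mathbf 1),\qquad p_{L^\vee}(s)=p_{L_2}(-\mathbf 1).$$

Applying (5), then Lemma 3.2.1, then (6), we obtain

$$\begin{aligned}
S_I(s)&=\sum_{L\in\mathcal L}(-1)^{[L:R]}\,p_{L_1}(-\mathbf 1)\,p_{L_2}(-\mathbf 1)\\
&=q^r\prod_{j=1,2}\ \sum_{L_j\in\mathcal L_j}(-1)^{[L_j:R_j]}\,p_{L_j}(-\mathbf 1)\\
&=q^r\,S_{I_1}(\mathbf 1)\,S_{I_2}(\mathbf 1).
\end{aligned}$$

This is (3), and Theorem 1.5.1 is proved. □

## A. Appendix

### A.1. A Gauss integral

The following computation is classical. The character $\psi$ is that of 2.3.

**LEMMA A.1.1.** — *Let $(V,h)$ be a non-degenerate hermitian space over $F'$, and let $M\subset V$ be a self-dual $\mathcal O'$-lattice. For an invertible self-adjoint operator $b$, put*

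$$\Gamma(b)=\int_M\psi\bigl(h(x,bx)\bigr)\,dx .$$

*Then $\Gamma(b^{-1})=(-q)^{-v(\det b)}\,\Gamma(b)$.*

*Proof.* Give $M$, $\mathcal O'$ and $\mathcal O$ volume $1$.

*Dimension one.* The norm is a surjective homomorphism on units. It therefore carries the measure on $\varpi^j\mathcal O'^\times$ to a multiple of the measure on $\varpi^{2j}\mathcal O^\times$. Comparing volumes, the multiple is $1+q^{-1}$. The characteristic function of $\bigcup_{j\geq0}\varpi^{2j}\mathcal O^\times$ is $\sum_{j\ge0}(-1)^j1_{\varpi^j\mathcal O}$ away from $0$. So, for $d\in F^\times$,

$$\int_{\mathcal O'}\psi(d\cdot x\bar x)\,dx=(1+q^{-1})\sum_{j\ge\max(0,-v(d))}(-q)^{-j}=(-q)^{\min(0,v(d))}. \tag{7}$$

*Diagonalization.* Every non-degenerate hermitian form $k$ on $V$ admits an orthogonal basis that is a basis of $M$. To see this, scale $k$ by a power of $\varpi$ so that its values on $M\times M$ generate $\mathcal O'$. Choose $y,z\in M$ with $\operatorname{Tr}_{F'/F}k(y,z)=1$. Then

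$$k(y+z,y+z)-k(y,y)-k(z,z)=1.$$

So $k(e,e)$ is a unit for some $e\in\{y,z,y+z\}$. This vector splits off orthogonally from $M$, and we continue by induction on the rank.

*The general case.* Choose a basis $(e_j)$ of $M$ that is orthogonal for $k(x,y)=h(x,by)$, and put $d_j=h(e_j,be_j)\in F^\times$. The vectors $e_j^*=d_j^{-1}be_j$ form the dual basis for $h$. Since $M$ is self-dual, they are again a basis of $M$. It follows that $v(\det b)=\sum_jv(d_j)$. Moreover, the form $h(x,b^{-1}y)$ is diagonal in the basis $(e_j^*)$, with entries $d_j^{-1}$. By (7),

$$\Gamma(b)=\prod_j(-q)^{\min(0,\,v(d_j))},\qquad \Gamma(b^{-1})=\prod_j(-q)^{\min(0,\,-v(d_j))}.$$

The lemma follows from the identity $\min(0,-m)=\min(0,m)-m$. □
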